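\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}^{N-1}}
\def\eN{\mathrm{e}_N}
\def\1{\mathbf{1}}
\let\e=\varepsilon
\let\vp=\varphi
\let\mc=\mathcal
\let\ol=\overline
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}
\title{\bf Asymptotic one-dimensional symmetry and convergence to fronts for general reaction terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider the solution of
\[
\partial_tu=\Delta u+f(u),\quad t>0,\ x\in\R^N,
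\]
whose initial datum is the indicator function of a possibly unbounded set $U$. When are all of its large-time local profiles planar fronts? We assume only that $f$ is $C^1$, that the state $1$ invades, and that $U$ is uniformly thick. We prove that the profiles reduce to the fronts and plateaus of the minimal propagating terrace if and only if $U$ is asymptotically convex, meaning that the midpoint of $y,z\in U$ lies at distance $o(|y-z|)$ from $U$ as $|y-z|\to+\infty$. The set of profiles is then determined exactly. This proves two conjectures of Hamel and Rossi: their De Giorgi type conjecture for general reaction terms, and their conjecture that only critical fronts appear in the Fisher-KPP case. In that case, asymptotic convexity is also necessary for the conclusion of their symmetry theorem.
\end{abstract}

\section{Introduction}

This paper concerns the local shape, for large times, of the solutions of
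\begin{equation}\label{eq}
\partial_tu=\Delta u+f(u),\quad t>0,\ x\in\R^N,\qquad u(0,\cdot)=\1_U,
\end{equation}
where $N\ge2$, $f\in C^1([0,1])$, $f(0)=f(1)=0$, and $U\subset\R^N$ is measurable and nonempty.

Two hypotheses from \cite{HR} are in force throughout. The first is the {\em invasion property}: there is $\rho>0$ such that the solution issued from $\1_{B_\rho}$ tends to $1$ locally uniformly as $t\to+\infty$. The second is that $U$ is thick at this scale:
\begin{equation}\label{thick}
d_{\mc H}(U,U_\rho)<+\infty,\qquad U_\rho:=\{x\in U:\dist(x,\partial U)\ge\rho\},
\end{equation}
where $d_{\mc H}$ is the Hausdorff distance. Invasion holds for positive and ignition reactions, for bistable ones with $\int_0^1f>0$, and for many multistable ones. It holds with every $\rho>0$ in the {\em Fisher-KPP case}, where $f>0$ in $(0,1)$ and $f(s)/s$ is nonincreasing, see \cite{AW}.

The large-time profiles of $u$ form the {\em $\Omega$-limit set}
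\[
\Omega(u):=\big\{\psi:\ u(t_n,x_n+\cdot)\to\psi\text{ locally uniformly, for some }t_n\to+\infty,\ x_n\in\R^N\big\}.
\]
A profile is {\em one-dimensional} if $\psi(x)=\Psi(x\cdot e)$ for some $e\in\Sph$, and {\em monotone} if $\Psi$ is.

Here is what is known. For bounded $U$, the profiles are one-dimensional by the reflection argument of Jones \cite{J}. They are identified as fronts in \cite{D,RRR} in the Fisher-KPP case, and in \cite{DM} for a class of multistable reactions. For sets lying between two half-spaces, we refer to \cite{BH,MN,P}, under various assumptions on $f$.

General unbounded sets were treated by Hamel and Rossi \cite{HR}. Let $\pi_x$ be the set of points of $\ol U$ nearest to $x$. Their geometric hypothesis is
\begin{equation}\label{opening}
\lim_{R\to+\infty}\ \sup_{\dist(x,U)=R}\mc O(x)\le0,\qquad
\mc O(x):=\sup_{\xi\in\pi_x,\ y\in U\setminus\{\xi\}}\frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}.
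\end{equation}
In the Fisher-KPP case, they prove under \eqref{opening} that every profile is one-dimensional, and constant or strictly monotone \cite[Theorem 2.2]{HR}. They conjecture that the nonconstant profiles are then critical fronts \cite[Conjecture 8.1]{HR}, and that their theorem holds for every $f$ with the invasion property \cite[Conjecture 8.2]{HR}.

Two later works are related to these questions. Guo, Hamel and Rossi \cite{GHR} show that $\Omega(u)$ {\em contains} fronts when $0$ and $1$ are weakly stable, even in periodic media. This does not rule out other profiles. Guo, Wang and Zhou \cite{GWZ} classify the entire solutions for concave $C^2$ reactions. Their classification is not used here.

We prove both conjectures of \cite{HR}, under a condition on $U$ which is weaker than \eqref{opening} and which is necessary for convergence to fronts.

\section{Statement of the main results}

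A general $f$ need not admit a front connecting $1$ to $0$. Its place is taken by the {\em minimal propagating terrace} \cite{DGM,FM}. This consists of zeros $1=a_0>a_1>\dots>a_m=0$ of $f$, speeds $0<c_1\le\dots\le c_m$, and decreasing functions $\vp_j$ with
\[
\vp_j''+c_j\vp_j'+f(\vp_j)=0\ \text{ in }\R,\qquad\vp_j(-\infty)=a_{j-1},\quad\vp_j(+\infty)=a_j.
\]
It is constructed in Lemma~\ref{lem:terrace}, which may be taken as its definition. We write $I_j:=(a_j,a_{j-1})$. In the positive, ignition and bistable cases, $m=1$ and $\vp_1$ is the front with minimal or unique speed. In the Fisher-KPP case, $c_1=2\sqrt{f'(0)}$.

We call $U$ {\em asymptotically convex} if
\begin{equation}\label{ac}
\dist\Big(\frac{y+z}2,U\Big)=o(|y-z|)\quad\text{as }|y-z|\to+\infty,\text{ uniformly for }y,z\in U.
\end{equation}

\begin{theorem}\label{thm:main}
Assume the invasion property and \eqref{thick}, and let $u$ solve \eqref{eq}. The following are equivalent:
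\begin{enumerate}
\item[$(i)$] $U$ is asymptotically convex;
\item[$(ii)$] every element of $\Omega(u)$ is one of the constants $a_0,\dots,a_m$, or a front $\vp_j(x\cdot e+s)$ with $1\le j\le m$, $e\in\Sph$, $s\in\R$.
\end{enumerate}
In the Fisher-KPP case, and also whenever $c_1^2>4f'(a_1)$, they are equivalent to
\begin{enumerate}
\item[$(iii)$] every element of $\Omega(u)$ is one-dimensional and monotone, possibly constant.
\end{enumerate}
\end{theorem}

Of course $(ii)$ implies $(iii)$ for every $f$. The inequality $c_1^2>4f'(a_1)$ holds as soon as $f'(0)\le0$ or $m\ge2$.

The next result says which fronts occur. As in \cite[Theorem 2.4]{HR}, let $\mc E$ be the set of all limits of $(x_n-\xi_n)/|x_n-\xi_n|$, where $\dist(x_n,U)\to+\infty$ and $\xi_n\in\pi_{x_n}$.

\begin{theorem}\label{thm:omega}
Under the hypotheses of Theorem~\ref{thm:main}, let $U$ be asymptotically convex and let $\dist(\cdot,U)$ be unbounded. Then
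\[
\Omega(u)=\{a_0,\dots,a_m\}\cup\big\{x\mapsto\vp_j(x\cdot e+s):\ 1\le j\le m,\ e\in\mc E,\ s\in\R\big\}.
\]
\end{theorem}

If $\dist(\cdot,U)$ is bounded, then $u\to1$ uniformly and $\Omega(u)=\{1\}$.

\begin{proposition}\label{pro:geom}
Condition \eqref{opening} implies \eqref{ac}. The Lipschitz subgraph
\[
U=\{x\in\R^N:\ x_2\le x_1\sin(\ln\ln(3+|x_1|))\}
\]
satisfies \eqref{thick} and \eqref{ac}, but not \eqref{opening}.
\end{proposition}

\begin{corollary}
Conjecture~8.2 of \cite{HR} is true. So is Conjecture~8.1, leaving aside the trivial cases in which $U$ is empty or relatively dense.
\end{corollary}

The example also answers a question of \cite[Section 8]: asymptotic one-dimensional symmetry does not imply \eqref{opening}, even for connected $U$.

We now explain the method. In \cite{HR}, the set $U$ is truncated to a thin cylinder and Jones' argument is applied. The truncation error is controlled by the subadditivity of $f$, which is not available here. We can only truncate $U$ at a distance $Rt$ with $R$ large, and reflection then gives monotonicity in a narrow cone around the expected direction, say $\eN$. This still provides a positive solution $-\partial_{x_N}u$ of the linearized equation. We use it as a weight in an $L^q$ estimate, with $q$ large, to show that near the point $ct\,\eN$ and up to exponentially small errors,
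\[
\partial_tu+w\cdot\nabla u\ge0\qquad\text{whenever }w_N\ge0\text{ and }|w|+w_N<2c.
\]
This inequality is the main new tool. It plays the role of a Li--Yau inequality \cite{LY}, with no concavity assumption on $f$, and it excludes oblique fronts of speed $c$. With it we identify the leading edge of each transition, and then the whole transition.

\medskip\noindent{\bf Outline of the paper.} Section~\ref{sec:prelim} contains the facts that hold for arbitrary $U$. The differential inequality is proved in Section~\ref{sec:ineq}. Section~\ref{sec:sym} proves the implication $(i)\Rightarrow(ii)$ and Theorem~\ref{thm:omega}. The converse implications and Proposition~\ref{pro:geom} are proved in Section~\ref{sec:conv}. Section~\ref{sec:open} lists what remains open.

\section{The terrace and some uniform estimates}\label{sec:prelim}

We set $K:=\max|f'|$ and denote the heat kernel by $G_t$. The first derivatives of a solution $u$ are strong solutions of $\mc L\,\cdot=0$, where
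\[
\mc L:=\partial_t-\Delta-f'(u).
\]
The fundamental solution $\Gamma(t,x;s,y)$ of $\mc L$ lies between $e^{\mp K(t-s)}G_{t-s}(x-y)$. All solutions of the nonlinear equation take values in $[0,1]$, and {\em entire} ones are defined in $\R\times\R^N$.

Fix $L>\max(\rho,d_{\mc H}(U,U_\rho))$. Let $\mc U$ be the class of nonempty measurable sets $V$ such that each point of $V$ is within distance $L$ of the center of a ball $B_\rho(y)\subset V$. Then $U\in\mc U$. The solution issued from $\1_V$ tends to $1$ on $\{\dist(\cdot,V)\le D\}$, uniformly in $V\in\mc U$, for each $D$.

If a measurable set $A$ meets $U$, let $U[A]$ be the union of $U\cap A$ and of the balls $B_\rho(y)\subset U$ with $\dist(y,U\cap A)\le L$. This truncation belongs to $\mc U$.

\subsection{Construction of the terrace}

The phase plane arguments below are classical \cite{AW,FM}. We give them because $f$ may be degenerate. Call $b\in(0,1]$ {\em admissible} if $f(b)=0$, $f>0$ in a left neighborhood of $b$, and $\int_s^bf>0$ for all $s\in[0,b)$.

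The invasion property makes $1$ admissible. Indeed, let $u$ be issued from $\1_{B_\rho}$. Since $\sup u(1,\cdot)<1$, comparison with constants shows that $f>0$ just below $1$. If the integral condition failed, then $s\mapsto\int_0^sf$ would have a largest global maximum point $\theta$ in $[0,1)$. The equation $\chi'=-(2\int_\chi^\theta f)^{1/2}$ would give a steady state decreasing from $1$ to $\theta$, at most exponentially fast. A translate of it, extended by $1$ if necessary, would lie above $u(1,\cdot)$ and prevent invasion.

For admissible $b$ and $c,\eta\ge0$, let $Q_{c,\eta}$ solve
\begin{equation}\label{Q}
Q'=2c\sqrt{Q^+}-2f\ \text{ in }[0,b],\qquad Q(b)=\eta,
\end{equation}
and put $Q_c:=Q_{c,0}$. The right-hand side is nondecreasing in $Q$. Hence the problem, solved from right to left, has a unique solution, which is continuous in the data, nonincreasing in $c$ and nondecreasing in $\eta$. Where $Q>0$, the function $q=\sqrt Q$ solves $q'=c-f/q$, and $\chi'=-q(\chi)$ implies $\chi''+c\chi'+f(\chi)=0$. We use three facts about solutions of the ODE in \eqref{Q}.
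\begin{itemize}
\item[(A)] If $Q(s_0)\ge0$ and $f>0$ in $(s_1,s_0)$, then $Q>0$ in $(s_1,s_0)$.
\item[(B)] If $\kappa>0$, and if $q>0$ and $f(s)\le\kappa(c-\kappa)(s-\theta)$ in $[\theta,\theta')$, then $q(s)\ge\kappa(s-\theta)$ there.
\item[(C)] If $f(a)=q(a)=0$ and $q>0$ just above $a$, then $q(s)/(s-a)$ tends to a root of $k^2-ck+f'(a)=0$ as $s\downarrow a$.
\end{itemize}
Fact (A) holds because $Q'=-2f$ where $Q\le0$, and (B) because $\kappa(s-\theta)$ is a subsolution. For (C), the ratio $\kappa(s)$ satisfies $(s-a)\kappa'=c-\kappa-(f'(a)+o(1))/\kappa$. Near $a$, it crosses any positive value other than a root in one direction only, so it has a limit in $[0,+\infty]$. The relation $q'=c-(f'(a)+o(1))/\kappa$ forces this limit to be a root.

\begin{lemma}\label{lem:terrace}
There are $1=a_0>\dots>a_m=0$, speeds $0<c_1\le\dots\le c_m$, and a continuous function $P\ge0$ on $[0,1]$ vanishing exactly at the $a_j$, with the following properties for $1\le j\le m$. The point $b=a_{j-1}$ is admissible, $Q_c>0$ in $[0,b)$ for $c<c_j$, and $Q_{c_j}=P^2$ in $I_j$. Moreover,
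\[
\lim_{s\downarrow a_j}\frac{P(s)}{s-a_j}=k_j,\quad\text{the larger root of }\ k^2-c_jk+f'(a_j)=0.
\]
\end{lemma}

\begin{proof}
Let $b$ be admissible. The set of $c'\ge0$ such that $Q_{c'}>0$ in $[0,b)$ contains $0$ and is relatively open by (A). It does not contain $2\sqrt K$, by (B) with $\theta=0$. So it is an interval $[0,c)$.

Then $Q_c\ge0$, and $Q_c$ has a largest zero $a$ in $[0,b)$. Either $a=0$ or $a$ is an interior minimum, so $f(a)=0$. Set $P:=\sqrt{Q_c}$ in $[a,b]$. If $\kappa>0$ lies strictly between the roots in (C), then (B), applied to $Q_{c'}$ with $c'\uparrow c$, gives $P\ge\kappa(s-a)$ near $a$. Thus $P$ selects the larger root.

Suppose that $a>0$. For $s<a$ we have
\[
2\int_s^af=Q_c(s)+2c\int_s^a\sqrt{Q_c}\ \ge0.
\]
If zeros $\theta$ of $f$ accumulated at $a$ from below, then $f'(a)=0$, and (B) with $c'\uparrow c$ would give $\sqrt{Q_c(a)}\ge c(a-\theta)/2>0$. Hence $f>0$ just below $a$. By (A) and the last identity, $a$ is admissible.

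We may therefore repeat the construction from $a$, and get $a^\sharp<a$ and a speed $c^\sharp$. If $c^\sharp<c'<c$, the function $Q_{c'}$ issued from $b$ exceeds $P^2$ at $a^\sharp$. Hence $(Q_{c'}-P^2)'\ge2(c'-c^\sharp)P$ in $(a^\sharp,a)$, and $c'\uparrow c$ gives $Q_c(a)>0$, which is false. So $c^\sharp\ge c$.

Starting from $b=1$, the process stops. Otherwise the $a_j$ would converge to a point where $f'=0$. Since $c_j\ge c_1$, (B) with $\theta=a_j$ would then give $P(a_{j-1})>0$ for large $j$.
\end{proof}

Since $P^2(s)\le2\int_s^{a_{j-1}}f$ in $I_j$, we have
\begin{equation}\label{Plip}
P(s)\le C\min_j|s-a_j|.
\end{equation}
The fronts are defined by $\vp_j'=-P(\vp_j)$. By uniqueness in \eqref{Q}, $\vp_j$ is, up to translation, the only decreasing front from $a_{j-1}$ to $a_j$ with speed $c_j$. Note also that $f'(a_j)\le0$ for $j<m$.

\begin{lemma}\label{lem:barrier}
$(a)$ Let either $0<c<c_j$ and $\lambda=0$, or $\lambda\in I_j$ and $c$ close enough to $c_j$. For every $\beta<a_{j-1}$ close enough to $a_{j-1}$, there are $\ell>0$ and a nonincreasing $\chi\in C^{1,1}((-\infty,\ell])$ with $\chi=\beta$ in $(-\infty,0]$, $\chi(\ell)=\lambda$, and $\chi''+c\chi'+f(\chi)\ge0$.

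$(b)$ For $c>c_j$, there is $g\in C([a_j,1])$ with $g(a_j)=0$, such that $g>P$ and $g'=c-f/g$ in $(a_j,1]$.
\end{lemma}

\begin{proof}
$(a)$ By continuous dependence and (A), the solution with $Q(\beta)=0$ is positive in $[\lambda,\beta)$. As $f(\beta)>0$, the corresponding profile goes from $\beta$ to $\lambda$ over a finite length.

$(b)$ Solve forward from $Q(a_j)=\eta>0$. Since $c_i\le c_j$ for $i\le j$, we get $(Q-P^2)'\ge2(c-c_j)P$ up to $s=1$. Let $\eta\downarrow0$.
\end{proof}

Whenever $g>0$ solves $g'=c-f/g$, it satisfies $g^2g''=g'f-f'g$, so that
\begin{equation}\label{Lg}
\mc L(g(u))=g''(u)\big(g(u)^2-|\nabla u|^2\big).
\end{equation}

\subsection{A gradient bound and a uniform spreading result}

The first estimate is in the spirit of Modica's \cite{Mo}. In dimension one it is the steepness property of the terrace \cite{DGM}.

\begin{lemma}\label{lem:grad}
Every entire solution $v$ satisfies $|\nabla v|\le P(v)$. Either $v$ is one of the constants $a_j$, or it takes all its values in a single interval $I_j$.
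\end{lemma}

\begin{proof}
Consider the class of entire solutions $v\le b:=a_{j-1}$, which is compact in $C^{1,2}_{loc}$. Fix $c\in(0,c_j)$. For $\eta>0$, the function $g_\eta:=\sqrt{Q_{c,\eta}}$ is positive in $[0,b]$. The bound $|\nabla v|\le g_\eta(v)$ holds in the whole class for large $\eta$.

Suppose that the least such $\eta$ is positive. By compactness, for some $v$ in the class and some $\nu\in\Sph$, the function $W:=g_\eta(v)-\partial_\nu v\ge0$ vanishes at $(0,0)$. Since $0\le g_\eta^2-|\nabla v|^2\le2g_\eta W$, \eqref{Lg} gives $|\mc LW|\le CW$. Thus $W=0$ for $t\le0$, which is impossible because $v$ is bounded. Letting $\eta\downarrow0$ and $c\uparrow c_j$, we get $|\nabla v|\le P(v)$ wherever $v\ge a_j$.

By \eqref{Plip}, at each time either $v>a_j$ everywhere or $v\le a_j$ everywhere. Both properties persist forward in time, so one of them holds for all times. The lemma follows by induction on $j$ and the strong maximum principle.
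\end{proof}

\begin{lemma}\label{lem:spread}
Let $0<c<c_j$ and $0<\beta<a_{j-1}$. There is $\tau>0$ such that every solution issued from $\1_V$, $V\in\mc U$, satisfies
\[
u(t+s,y)\ge\min\big(u(t,x),\beta\big)\quad\text{for all }t\ge0,\ s\ge\tau,\ |y-x|\le cs.
\]
\end{lemma}

\begin{proof}
Pick $c<c'<c''<c_j$. Take $\chi$ from Lemma~\ref{lem:barrier}$(a)$ with speed $c''$ and $\lambda=0$, with top value $\beta_0$ such that $f>0$ in $[\beta_0,a_{j-1})$. Extend it by $0$. For $R=(N-1)/(c''-c')$, the function $\chi(|x|-R-c't)$ is a subsolution.

We may assume that $\beta$ is as close to $a_{j-1}$ as we wish. By Lemma~\ref{lem:grad}, \eqref{Plip} and compactness, there is then $t_0$ such that $u(t,x)\ge\beta$ and $t\ge t_0$ imply $u(t,\cdot)\ge\beta_0$ in $B_{R+\ell}(x)$. If instead $u(t,x)\ge\beta$ and $t\le t_0$, then $\dist(x,V)$ is bounded, and invasion gives the same inequality at time $t+t_1$, with $t_1$ fixed. In both cases $u(t+s,\cdot)\ge\beta_0$ in $B_{c'(s-t_1)}(x)$ for $s>t_1$.

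A solution which is at least $\beta_0$ in a large enough ball exceeds $\beta$ at its center after a fixed time, by comparison with the ODE. This proves the lemma at the points where $u(t,x)\ge\beta$.

Consequently, for $s\ge\tau$ and $|h|\le cs$, the function $\big(\min(u,\beta)-u(\cdot+s,\cdot+h)\big)^+$ vanishes initially and on $\{u\ge\beta\}$. It is a bounded subsolution of $\partial_t-\Delta-K$, so it is zero.
\end{proof}

\subsection{Tails}\label{sec:tails}

Fix $j$ and write $a=a_j$, $c=c_j$, $k=k_j$, $r=f'(a)$. Thus $k^2+r=ck$ and $k\ge c/2$. Put
\[
E_\kappa(t,x):=e^{-\kappa\cdot x+(|\kappa|^2+r)t},\qquad\kappa\in\R^N.
\]
We use Widder's theorem \cite{W,LZ}: a positive solution of $\partial_tz=\Delta z+rz$ in $\R\times\R^N$ with $z(0,0)=1$ has the form $z=\int E_\kappa\,d\mu_z(\kappa)$, for a probability measure $\mu_z$.

If $|\nabla z|\le kz$, then $\supp\mu_z\subset\ol{B_k}$. Replacing $z$ by $z(t-s,x-2s\kappa_0)$ multiplies the measure by a constant times $e^{-s|\kappa-\kappa_0|^2}$. Letting $s\to+\infty$, we find that
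\begin{equation}\label{pure}
\text{for $\kappa_0\in\supp\mu_z$, $E_{\kappa_0}$ is a $C^1_{loc}$ limit of positive multiples of translates of $z$.}
\end{equation}

A {\em limit solution} is a locally uniform limit of functions $u_n(t_n+\cdot,x_n+\cdot)$, where $t_n\to+\infty$ and $u_n$ is issued from $\1_{U_n}$ with $U_n\in\mc U$. Let $v_i$ be limit solutions with $a<v_i(0,0)\to a$, and set $z_i:=(v_i-a)/(v_i(0,0)-a)$. By Lemma~\ref{lem:grad}, $z_i>0$ and $|\nabla z_i|\le Cz_i$. As $z_i$ solves a linear equation with bounded potential, the Gaussian bounds also control its variation in time. So a subsequence converges in $C^{1,2}_{loc}$ to a function $z$ as above, with $|\nabla z|\le kz$. We call $z$ a {\em tail} of the family $(v_i)$.

The next proof lets the level sets outrun an exponential barrier, an idea used by Zlato\v s \cite{Z} to bound the width of fronts.

\begin{lemma}\label{lem:fast}
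If $k>c/2$, then every tail satisfies $\supp\mu_z\subset\partial B_k$.
\end{lemma}

\begin{proof}
Let $k'\in(c/2,k)$, so that $k'^2+r<ck'$. Choose $c'\in(0,c)$, $r'>r$ and $A>0$ with $k'^2+Nk'/A+r'\le c'k'$. Take $\lambda_0\in I_j$ such that $f(s)\le r'(s-a)$ in $[a,\lambda_0]$, and let $\tau$ be given by Lemma~\ref{lem:spread} for $c'$ and $\lambda_0$.

Let $u$ be issued from a set of $\mc U$. Suppose that $u(t_0,\cdot)<\lambda$ in $B_R(x_0)$, with $a<\lambda\le\lambda_0$ and $t_0>\tau$. Then $u<\lambda$ for $0\le t\le t_0-\tau$ and $|x-x_0|<R+c'(t_0-t)$. In particular $u=0$ at the bottom of this region. By comparison in the region,
\[
u-a\le(\lambda-a)\exp\Big(k'\big(\sqrt{A^2+|x-x_0|^2}-R-c'(t_0-t)\big)\Big).
\]
Passing to the limit twice gives $z(t-\tau,x)\le e^{k'(A-R)}\sup_{B_R(x)}z(t,\cdot)$ for all $t,x,R$. By \eqref{pure}, $E_\kappa$ satisfies the same inequality for $\kappa\in\supp\mu_z$. Hence $|\kappa|\ge k'$.
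\end{proof}

\section{A differential inequality}\label{sec:ineq}

In this section and in Sections~\ref{sec:edge}--\ref{sec:whole}, $u_n$ is issued from $\1_{U_n}$, where, for some fixed $R_0$,
\begin{equation}\label{setting}
U_n\in\mc U,\qquad0\in\ol{U_n},\qquad U_n\subset B_{R_0T_n}\cap\{x_N\le o(T_n)\},\qquad T_n\to+\infty.
\end{equation}
We usually write $u,T$ for $u_n,T_n$. All statements are for $n$ large, and constants do not depend on $n$. We set
\[
p:=-\partial_{x_N}u.
\]
Exponential supersolutions and interior estimates give, for every $\kappa>0$ and $t\ge1$,
\begin{equation}\label{expo}
u+|\nabla u|\le C_\kappa e^{(\kappa^2+K)t}\min\big(e^{-\kappa(x_N-o(T))},\,e^{-\kappa(|x|-R_0T)}\big).
\end{equation}

\begin{proposition}\label{pro:ineq}
Let $w\in\R^N\setminus\{0\}$ and $c>0$ satisfy $w_N\ge0$ and $|w|+w_N<2c$. There is $\delta>0$ such that
\[
\partial_tu+w\cdot\nabla u\ge-e^{-\delta T}\quad\text{in }\ \mc Q_\delta:=\{|t-T|\le\delta T,\ |x-cT\eN|\le\delta T\}.
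\]
\end{proposition}

We begin with rough bounds. The third one is a Harnack inequality of the type used in \cite{BHR}.

\begin{lemma}\label{lem:rough}
Let $\mc K$ be a compact subset of $\{t>0,\ x_N>0\}$, let $\ell>0$ and $\theta\in(0,1)$. There is $C$ such that, at every $(t,x)\in T\mc K$,
\[
|\nabla u|\le Cp,\qquad p\ge e^{-CT},\qquad\sup_{|s|,|h|\le\ell}|\nabla u(t+s,x+h)|\le Cp^{1-\theta},\qquad(\partial_tu)^-\le Cp^{1-\theta}.
\]
\end{lemma}

\begin{proof}
For $\nu$ in a fixed neighborhood of $\eN$, the set $U_n$ lies in $\{y:(y-x)\cdot\nu<0\}$. Comparing $u$ with its reflection across the boundary of this half-space, as in \cite{J}, gives $\partial_\nu u(t,x)<0$. This is the first bound.

For small $\e>0$, Lemma~\ref{lem:spread} and \eqref{expo} show that $u(\e T,s\eN)$ drops from above $1/2$ to below $1/4$ between $s=c_1\e T/2$ and $s=C\e T$. So $p\ge1/(CT)$ somewhere on this segment. A Harnack chain of length $O(T)$ gives the second bound.

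For large $S$ we have $G_{S+s}(y+h)\le CG_S(y)^{1-\theta/2}$ when $|s|,|h|\le\ell$. As $\nabla u$ is bounded, H\"older's inequality gives
\[
|\nabla u(t+s,x+h)|\le C\Big(\int G_S(x-y)|\nabla u(t-S,y)|\,dy\Big)^{1-\theta}.
\]
By the first bound in a neighborhood of $\mc K$, the integral is at most
\[
C\int\Gamma(t,x;t-S,y)\,p(t-S,y)\,dy+e^{-T^2/C}=Cp(t,x)+e^{-T^2/C}.
\]
The third bound now follows from the second.

Finally, take $\beta<1$ with $f\ge0$ in $[\beta,1]$, and $\tau$ from Lemma~\ref{lem:spread} with $j=1$. By interior estimates for $\nabla u$, the number $M:=\max_{[t,t+\tau]}|\Delta u(\cdot,x)|$ is at most $Cp(t,x)^{1-\theta}$. If $f(u(t,x))<-M$, then $u(t,x)<\beta$, and $u(\cdot,x)$ stays strictly below $u(t,x)$ in $(t,t+\tau]$. This contradicts Lemma~\ref{lem:spread}. Hence $\partial_tu(t,x)\ge-2M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:ineq}]
Fix $\xi$ with $(|w|+w_N)/2<\xi<c$, and set
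\[
\mu:=|w|/2<\xi,\qquad Z(t,x):=e^{-\mu(x_N-\xi t)}.
\]
For $\e>0$ let $D_\e:=\{\e T\le t\le2T,\ x_N\ge\e T,\ |x|\le T/\e\}$. There is $C_0$, independent of $\e$, such that for small $\e$
\begin{equation}\label{layer}
p^{1/2}\le AZ\quad\text{in }D_\e\setminus D_{2\e},\qquad A:=e^{C_0\e T}.
\end{equation}
This is clear where $x_N\le2\e T$. It follows from \eqref{expo} with $\kappa=2\mu$ where $t\le2\e T$, and with $\kappa=4\mu$ where $|x|\ge T/(2\e)$. We fix such an $\e$, so small that $4C_0\e<\mu(c-\xi)$ and that $D_{2\e}$ contains some $\mc Q_\delta$.

\step{Step 1: $u$ can decrease quickly only where $p$ is very small.} Let $F:=(\partial_tu)^-$. We claim that for every small $\theta>0$ there is $C_\theta\ge1$ with
\begin{equation}\label{F}
F\le C_\theta\,p^{1-\theta}(AZ)^\theta\quad\text{in }D_\e.
\end{equation}
In $D_\e\setminus D_{2\e}$ this follows from \eqref{layer} and Lemma~\ref{lem:rough} with $\theta/2$. We propagate it by time steps of a fixed length $S$.

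Since $f'(1)\le0$, there is $\beta<1$ with $f'\le\mu(\xi-\mu)/2$ in $[\beta,1]$. Take $\tau$ from Lemma~\ref{lem:spread} with $j=1$, and $S\ge\tau+2$ such that $e^{K(1+\tau)-\mu(\xi-\mu)S/2}\le1/8$. Given $(s+S,x)\in D_{2\e}$, write $\Gamma(y):=\Gamma(s+S,x;s,y)$. We show that there is a function $0\le\gamma<1$ such that
\begin{equation}\label{contract}
F(s+S,x)\le\int\Gamma\,(1-\gamma)\,F(s,\cdot),\qquad\int\Gamma\,(1-\gamma)^{1/\theta}Z(s,\cdot)\le\frac14Z(s+S,x),
\end{equation}
for all $\theta$ below a threshold independent of $n,s,x$.

Suppose first that $u(s+1,\cdot)\ge\beta$ in $B_\Lambda(x)$. Then $u\ge\beta$ in this ball from time $s+1+\tau$ on. By the Feynman--Kac formula,
\[
\frac{\int\Gamma\,Z(s,\cdot)}{Z(s+S,x)}\le e^{K(1+\tau)+\mu(\xi-\mu)S/2}\,e^{(\mu^2-\mu\xi)S}+o(1)\le\frac18+o(1)
\]
uniformly as $\Lambda\to+\infty$. The error accounts for the paths leaving the ball. We fix $\Lambda$ large, and \eqref{contract} holds with $\gamma=0$.

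Otherwise $u(s+1,x')<\beta$ for some $x'\in B_\Lambda(x)$, and so $u(s+1+\tau,x')\ge u(s+1,x')$. Let $h^\pm\ge0$ solve $\mc Lh^\pm=0$ with data $(\partial_tu)^\pm$ at time $s$, so that $\partial_tu=h^+-h^-$. Harnack's inequality and the Gaussian bounds give
\[
Ch^+(s+S,x)\ge\int_{s+1}^{s+1+\tau}\!h^+(t,x')\,dt\ge\int_{s+1}^{s+1+\tau}\!h^-(t,x')\,dt\ge\frac1C\int e^{-|x-y|^2}F(s,y)\,dy.
\]
As $\Gamma$ is bounded and $F=(h^--h^+)^+$, the first part of \eqref{contract} holds with $\gamma(y)=\gamma_0e^{-|x-y|^2}$, for a fixed $\gamma_0\in(0,1)$. The second part holds for small $\theta$, by the Gaussian upper bound and dominated convergence.

Now assume \eqref{F} at time $s$. It then holds in $B_{\e T}(x)$, and the exterior of this ball contributes at most $e^{-T^2/C}$ to the integrals of $\Gamma F$ and $\Gamma|p|$. By \eqref{contract} and H\"older's inequality,
\[
F(s+S,x)\le C_\theta\big(p(s+S,x)+e^{-T^2/C}\big)^{1-\theta}\big(AZ(s+S,x)/4\big)^\theta+e^{-T^2/C}.
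\]
Since $p,Z\ge e^{-CT}$ in $D_\e$, the factor $4^{-\theta}$ absorbs the errors. This proves \eqref{F}.

\step{Step 2: a weighted identity.} We use an exponential weight, as in Davies' method \cite{Da}. By Lemma~\ref{lem:rough}, there is an integer $M$ with $|w\cdot\nabla u|\le M\mu p$ in $D_\e$. For $0\le i\le M$, set
\[
w^i:=\frac iM\,w,\qquad\omega_i:=-\frac{\partial_tu+w^i\cdot\nabla u}p,\qquad\text{so that }|\omega_i-\omega_{i-1}|\le\mu.
\]
Let $\zeta(x)\in[0,1]$ be a smooth cutoff with $|\nabla\zeta|\le1$, supported in the spatial section of $D_\e$ and equal to $1$ on that of $D_{2\e}$. For $q>2$ and $\e T\le t\le2T$, define
\[
J_{i,q}(t):=\int p^2(\omega_i^+)^q\,\Theta\,dx,\qquad\Theta:=\zeta^2Z^{-2}.
\]
Write $\omega=\omega_i$ and $\tilde w:=w^i-\omega\eN$. The function $\omega$ is a quotient of two solutions of the linearized equation. Differentiating $\omega p=-\partial_tu-w^i\cdot\nabla u$ in $x_N$ gives a second relation. Thus
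\[
p^2\partial_t\omega=\operatorname{div}(p^2\nabla\omega),\qquad\partial_tp=-\tilde w\cdot\nabla p+p\,\partial_{x_N}\omega.
\]
Let $H(\omega):=(\omega^+)^q$ and $Y:=\nabla\Theta/\Theta=|w|\eN+2\nabla\zeta/\zeta$. Integrating by parts, with $\operatorname{div}\tilde w=-\partial_{x_N}\omega$, we obtain
\[
J_{i,q}'=\int p^2\Theta\Big[-H''|\nabla\omega|^2+\big(H'(\tilde w-Y)+H\eN\big)\cdot\nabla\omega+H\,\big(\tilde w\cdot Y-|w|\xi\big)\Big].
\]
The reaction term does not appear in this identity. Maximizing over $\nabla\omega$ yields
\begin{equation}\label{J}
J_{i,q}'\le\int p^2(\omega^+)^q\,\Theta\,B,\qquad B:=\frac q{4(q-1)}\Big|\tilde w-Y+\frac\omega q\eN\Big|^2+\tilde w\cdot Y-|w|\xi.
\end{equation}

\step{Step 3: conclusion.} Taking $\theta=2/q$ in \eqref{F}, we have for all large $q$
\begin{equation}\label{base}
p^2(\omega_0^+)^qZ^{-2}\le C_qA^2\quad\text{in }D_\e.
\end{equation}
Together with \eqref{layer} and the boundedness of $p$, this gives $p^2(1+\omega_i^+)^qZ^{-2}\le C_qA^2$ in $D_\e\setminus D_{2\e}$. Hence $J_{i,q}(\e T)$, and the contribution of $\{\nabla\zeta\ne0\}$ to \eqref{J}, are at most $CT^NA^2$.

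Elsewhere $Y=|w|\eN$. If $0\le\omega\le|w|$, then $|\tilde w+Y|\le|w+Y|$ because $w_N\ge0$. Therefore, for large $q$,
\[
B=\frac14|\tilde w+Y|^2-|w|\xi+O(1/q)\le|w|\Big(\frac{|w|+w_N}2-\xi\Big)+O(1/q)<0.
\]
If $\omega>|w|=2\mu$ and $i\ge1$, then $\omega\le2\omega_{i-1}$ and $B\le C\omega^2$. Altogether,
\[
J_{i,q}'\le CJ_{i-1,q+2}+CT^NA^2.
\]
Starting from \eqref{base}, induction on $i$ gives $J_{M,q}\le CT^{N+M}A^2$ for all large $q$.

Fix such a $q$. For small $\delta$ we have $Z^{-2}\ge e^{\mu(c-\xi)T}$ in $\mc Q_{2\delta}$. Since $p$ is bounded, the choice of $\e$ shows that the $L^q$ norm of $p\,\omega_M^+=(\partial_tu+w\cdot\nabla u)^-$ on each time section of $\mc Q_{2\delta}$ is exponentially small in $T$. This function is uniformly Lipschitz in $x$, so it is exponentially small pointwise in $\mc Q_\delta$. We conclude by decreasing $\delta$.
\end{proof}

\section{Asymptotic one-dimensional symmetry}\label{sec:sym}

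The implication $(i)\Rightarrow(ii)$ and Theorem~\ref{thm:omega} will follow from the next statement.

\begin{theorem}\label{thm:local}
Assume \eqref{setting}. If $d_n\ge0$ and $u_n(T_n,d_n\eN)\to\lambda\in I_j$, then, locally uniformly,
\[
u_n(T_n+t,d_n\eN+x)\to\vp_j\big(x_N-c_jt+\vp_j^{-1}(\lambda)\big).
\]
\end{theorem}

We keep the notation $a,c,k,r$ of Section~\ref{sec:tails}, and put $b=a_{j-1}$. For $c'>c$, let $g$ be given by Lemma~\ref{lem:barrier}$(b)$, and let $\ol\chi'=-g(\ol\chi)$, $\ol\chi(0)=1$. By comparison, $u\le\ol\chi(x_N-c't-o(T))$ wherever the argument is nonnegative. With Lemma~\ref{lem:spread}, we get for $T/2\le t\le2T$ and each $\e>0$:
\begin{equation}\label{macro}
u\ge b-o(1)\ \text{ if }|x|\le(c-\e)t,\qquad u\le a+o(1)\ \text{ if }x_N\ge(c+\e)t.
\end{equation}
In particular $d_n/T_n\to c$.

A sequence $(t_n,y_n)$, possibly defined only along a subsequence of indices, is said to be {\em near the front} if $(t_n,y_n)/T_n\to(1,c\eN)$. By a diagonal argument, a property which eventually holds along every such sequence holds in some $\mc Q_\delta$.

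Let $\mc A$ be the set of limits of $u_n(t_n+\cdot,y_n+\cdot)$ along sequences near the front. It is compact in $C^{1,2}_{loc}$ and translation invariant. By Lemma~\ref{lem:rough} and Proposition~\ref{pro:ineq}, every $v\in\mc A$ satisfies
\begin{equation}\label{cone}
|\nabla v|\le-C\partial_{x_N}v,\qquad\partial_tv+w\cdot\nabla v\ge0\ \text{ whenever }w_N\ge0,\ |w|+w_N\le2c.
\end{equation}

\subsection{The leading edge}\label{sec:edge}

\begin{lemma}\label{lem:edge}
Every tail of a sequence in $\mc A$ equals $E_{k\eN}=e^{-k(x_N-ct)}$. If $k=c/2$, then $a=0$ and moreover $u_n(t_n+\cdot,y_n+\cdot)/u_n(t_n,y_n)\to E_{k\eN}$ in $C^{1,2}_{loc}$, along every sequence near the front with $u_n(t_n,y_n)\to0$.
\end{lemma}

\begin{proof}
\step{Step 1: no oblique exponent.} Let $z$ be as in Widder's theorem, with $|\nabla z|\le kz$, and suppose that it satisfies \eqref{cone}. If $k\nu\in\supp\mu_z$ with $|\nu|=1$, then $E_{k\nu}$ satisfies \eqref{cone}, by \eqref{pure}. Hence $\nu_N>0$, and $w\cdot\nu\le c$ for all $w$ as in \eqref{cone}. The choice $w=2c\nu/(1+\nu_N)$ gives $\nu=\eN$. Thus
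\begin{equation}\label{sphere}
\supp\mu_z\cap\partial B_k\subset\{k\eN\}.
\end{equation}
With Lemma~\ref{lem:fast}, this settles the case $k>c/2$. From now on $k=c/2$, so that $r=k^2>0$ and $a=0$. We write $\kappa:=-\nabla u/u$.

\step{Step 2: a gradient bound deep in the tail.} Take $g$ from Lemma~\ref{lem:barrier}$(b)$ with a speed $c'>c$. By (C) and $g>P$, the ratio $g(s)/s$ tends to the larger root $\hat k>k$ of $\hat k^2-c'\hat k+r=0$. Then $g'(s)\to\hat k$ and $sg''(s)\to0$ as $s\to0$. Also $\ol\chi(s)\le Ce^{-ks}$, and since $c'>c$ is arbitrary,
\begin{equation}\label{upper}
u\le e^{-k(x_N-ct)+o(T)}\quad\text{for }t\le2T,\ x\in\R^N.
\end{equation}

Choose $\eta>0$ with $(1-\eta)\hat k^2>r$. Where $\Phi:=|\nabla u|-g(u)$ is positive, \eqref{Lg} and $\mc L|\nabla u|\le0$ give, as $u\to0$,
\[
\frac{\mc L\Phi}\Phi\le2|g''(u)||\nabla u|=o(1)|\kappa|,\qquad\frac{\mc L(u^{1-\eta})}{u^{1-\eta}}=\eta\big((1-\eta)|\kappa|^2-r\big)+o(1).
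\]
At these points $|\kappa|\ge\hat k-o(1)$. So the second quotient exceeds the first by a constant $\gamma>0$, provided $u\le\lambda_0$ with $\lambda_0$ small.

By Lemma~\ref{lem:grad} and compactness, there is $t_0$ such that $\Phi\le0$ when $u\ge\lambda_0$ and $t\ge t_0$. For $t_0$ large we also have $|\nabla u|\le Cu^{1-\eta/2}$ when $t\ge t_0$, by interior estimates and the H\"older argument of Lemma~\ref{lem:rough} applied to $u$. Thus $\Phi^+/u^{1-\eta}$ is bounded and tends to $0$ as $|x|\to\infty$. The maximum principle applied to this quotient gives
\[
|\nabla u|\le g(u)+Ce^{-\gamma t}\quad\text{for }t\ge t_0.
\]

By \eqref{macro} and the Gaussian lower bound, $u\ge e^{-C\delta T}$ in $\mc Q_\delta$, with $C$ independent of small $\delta$. Hence $|\nabla u|\le Cu$ in some $\mc Q_\delta$. As in Section~\ref{sec:tails}, we deduce that $|\partial_tu|\le Cu$ in a smaller box, and that the normalized functions in the statement are relatively compact.

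Near the front $u\ge e^{-o(T)}$, so exponentially small errors disappear after normalization. Any limit $z$ therefore satisfies \eqref{cone} and, letting $c'\downarrow c$, $|\nabla z|\le kz$. So it satisfies \eqref{sphere}.

\step{Step 3: no slow exponent.} Fix $\e>0$. There are $k'\in(0,k)$ and $\lambda_0,\delta>0$ such that, in $\mc Q_\delta$,
\begin{equation}\label{slow}
u\le\lambda_0\ \text{ and }\ \partial_tu>(c+\e)p\quad\Longrightarrow\quad|\kappa|\le k'.
\end{equation}
Otherwise some limit $z$ would have $|\nabla z|=k$ and $\partial_tz\ge-(c+\e)\partial_{x_N}z$ at $(0,0)$. The equality and \eqref{sphere} force $z=E_{k\eN}$, which violates the inequality.

Choose $\eta>0$ with $(1+\eta)k'^2<r$, and for a new small $\gamma>0$ set
\[
W:=u^{1/2}\,e^{-k(x_N-ct)/2+\gamma\psi},\qquad\psi:=T-t+\sqrt{1+|x-cT\eN|^2}-\frac{\delta T}2.
\]
Where $|\kappa|\le k'$, we compute, as $u\to0$,
\[
\frac{\mc L(u^{1+\eta})}{u^{1+\eta}}=\eta\big(r-(1+\eta)|\kappa|^2\big)+o(1),\qquad\frac{\mc LW}W=\frac14|\kappa-k\eN|^2+O(\gamma)+o(1).
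\]
We fix $\gamma$ and decrease $\lambda_0$ so that both are positive when $u\le\lambda_0$. In $\mc Q_\delta\cap\{t\le T+\delta T/4\}$, consider
\[
F:=\partial_tu-(c+\e)p-Mu^{1+\eta}-W,
\]
with $M$ so large that $F\le0$ where $u\ge\lambda_0$. By \eqref{slow}, $\mc LF\le0$ where $F>0$. On the parabolic boundary $\psi\ge\delta T/4$, so \eqref{upper} gives $W\ge e^{\gamma\delta T/4-o(T)}u\ge\partial_tu$ there. Hence $F\le0$ throughout.

Near the front, $W/u\le e^{-\gamma\delta T/2+o(T)}$. As $\e$ is arbitrary, every limit $z$ satisfies
\[
0\ge(\partial_tz+c\,\partial_{x_N}z)(0,0)=\int|\kappa-k\eN|^2\,d\mu_z(\kappa).
\]
Thus $z=E_{k\eN}$. By a diagonal argument, the tails of sequences in $\mc A$ are among these limits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:whole}

For $v\in\mc A$ write $p_v:=-\partial_{x_N}v$. Lemma~\ref{lem:edge} implies that
\begin{equation}\label{edge}
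\frac{p_v}{v-a}\to k\quad\text{and}\quad\frac{\partial_tv}{p_v}\to c\qquad\text{as }v(t,x)\downarrow a,
\end{equation}
uniformly in $v\in\mc A$ and $(t,x)$. Let $\mc A_j$ be the set of $v\in\mc A$ with values in $I_j$. By Lemma~\ref{lem:grad}, it suffices to show that these functions are translates of $\vp_j(x_N-ct)$.

\step{Step 1: each $v\in\mc A_j$ tends to $b$ and $a$ at the two ends of every vertical line.} By translation invariance, we only consider the line through the origin at time $0$. Let $(t_n,y_n)$ generate $v$, and write $y_n=(y_n',y_{n,N})$.

Fix $\lambda_0\in I_j$ such that $p_{\tilde v}\ge k(\tilde v-a)/2$ wherever $\tilde v\in\mc A$ lies in $(a,\lambda_0]$. For some $\e>0$ and any $\beta\in(v(0,0),b)$ close to $b$, Lemma~\ref{lem:barrier}$(a)$ provides a profile $\chi$ with speed $c+2\e$, going from $\beta$ down to $\lambda_0=\chi(\ell)$. Put $R:=(N-1)/\e$.

Take any $\lambda\in(a,v(0,0))$ close to $a$. By \eqref{edge} and the first part of \eqref{cone}, there is $D$ such that every $\tilde v\in\mc A$ with $\tilde v(0,0)=\lambda$ satisfies
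\[
\partial_t\tilde v(0,0)<(c+\e)p_{\tilde v}(0,0),\qquad\tilde v(0,\cdot)>\lambda_0\ \text{ in }\ol{B_{R+\ell}(-D\eN)}.
\]
By \eqref{macro} and $p>0$, the equation $u(t,y_n',h(t))=\lambda$ defines a $C^1$ function $h(t)=ct+o(T)$. It follows that there is $\delta>0$ such that, for $t_n-\delta T\le t\le t_n$, we have $h'(t)\le c+\e$, and $u(t,\cdot)>\lambda_0$ in the closed ball of radius $R+\ell$ centered at $(y_n',h(t)-D)$. The point
\[
X(t):=\big(y_n',\ h(t_n)-D+(c+\e)(t-t_n)\big)
\]
lies below this center. By monotonicity, $u(t,\cdot)>\lambda_0$ in $\ol{B_{R+\ell}(X(t))}$.

In this moving ball, $\chi(|x-X(t)|-R)$ is a subsolution, equal to $\lambda_0$ on the boundary. At $t=t_n-\delta T$ we have $|X(t)|=ct-\e\delta T+o(T)$, so $u\ge\beta$ in the ball by \eqref{macro}. Comparison gives $u(t_n,X(t_n))\ge\beta$.

Since $\lambda<v(0,0)<\beta$, we deduce that $h(t_n)-D\le y_{n,N}\le h(t_n)$. Thus $v(0,\cdot)$ takes both values $\lambda$ and $\beta$ on the vertical axis. As $v$ is monotone in $x_N$, the claim follows. In particular $p_v>0$, by the strong maximum principle.

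\step{Step 2: the vertical speed equals $c$.} The ratio $\sigma:=\partial_tv/p_v$ is at least $c$, by \eqref{cone} with $w=c\eN$. Take any $\beta\in I_j$ with $f'\le c^2/8$ in $[\beta,b]$. Let $\sigma_0$ be the supremum of $\sigma$ over all $v\in\mc A_j$ and all points where $v\le\beta$.

Suppose that $\sigma_0>c$. By \eqref{edge} and compactness, $\sigma_0$ is finite and is attained at $(0,0)$ by some $v$ with $v(0,0)\le\beta$. The function $F:=(\partial_tv-\sigma_0p_v)^+$ vanishes on $\{v\le\beta\}$, so it is a bounded subsolution of $\partial_t-\Delta-c^2/8$.

By \eqref{cone}, $\partial_tv\ge c|\nabla v|$. Hence $v(-s,\cdot)\le\beta$ in $B_{cs}$ for $s>0$, and
\[
F(t,x)\le Ce^{c^2(t+s)/8}\int_{|y|\ge cs}G_{t+s}(x-y)\,dy\longrightarrow0\quad\text{as }s\to+\infty.
\]
So $\partial_tv\le\sigma_0p_v$ everywhere, with equality at $(0,0)$. By the strong maximum principle, $\sigma\equiv\sigma_0$ for $t\le0$. This contradicts Step~1 and \eqref{edge}. Letting $\beta\uparrow b$, we conclude that $\partial_tv=cp_v$ for all $v\in\mc A_j$.

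\step{Step 3: one-dimensional symmetry.} For small $w'\in\R^{N-1}$, the vector $w=(w',c-|w'|^2/(4c))$ satisfies $|w|+w_N=2c$. By \eqref{cone} and Step~2,
\[
w'\cdot\nabla_{x'}v+\frac{|w'|^2}{4c}\,p_v\ge0.
\]
Hence $\nabla_{x'}v=0$. So $v$ is a decreasing planar front from $b$ to $a$ with speed $c$, that is, a translate of $\vp_j(x_N-ct)$.\qed

\subsection{Proof of $(i)\Rightarrow(ii)$ and of Theorem~\ref{thm:omega}}

Let $U$ be asymptotically convex. Suppose that $t_n\to+\infty$ and $u(t_n+\cdot,x_n+\cdot)\to v$. If $v$ is none of the constants $a_j$, then $v(0,0)\in I_j$ for some $j$, by Lemma~\ref{lem:grad}. Set $d_n:=\dist(x_n,U)$. By Lemma~\ref{lem:spread} and the Gaussian upper bound, $d_n/t_n$ stays in a compact subset of $(0,+\infty)$.

Take $\xi_n\in\pi_{x_n}$. Along a subsequence, $(x_n-\xi_n)/d_n\to e\in\mc E$. For each $n$, we use orthonormal coordinates in which $\xi_n=0$ and $x_n=d_n\eN$.

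Any local Hausdorff limit $\mc C$ of the sets $\ol U/d_n$ is closed, and is stable under taking midpoints by \eqref{ac}. So it is convex. The origin is a point of $\mc C$ nearest to $\eN$, whence $\mc C\subset\{x_N\le0\}$. Therefore, for every $R$, the sets $U_n:=U[B_{Rt_n}]$ satisfy \eqref{setting} with $T_n=t_n$.

The corresponding solutions obey
\[
0\le(u-u_n)(t,x)\le e^{Kt}\int_{|y|\ge Rt_n}G_t(x-y)\,dy.
\]
For $R$ large, this tends to $0$ at bounded distance from $(t_n,x_n)$. Theorem~\ref{thm:local} gives, in the original coordinates,
\[
v(t,x)=\vp_j\big(x\cdot e-c_jt+\vp_j^{-1}(v(0,0))\big).
\]
This proves $(ii)$ and one inclusion in Theorem~\ref{thm:omega}.

Conversely, let $e\in\mc E$ be generated by $x_n,\xi_n$, and let $\lambda\in I_j$. By invasion there are times $t_n$ with $u(t_n,x_n)=\lambda$, and $t_n\to+\infty$ because $d_n\to+\infty$. The above shows that $\vp_j(x\cdot e+\vp_j^{-1}(\lambda))\in\Omega(u)$. Finally, $\mc E\ne\emptyset$ and $\Omega(u)$ is closed under locally uniform limits, so it contains all the $a_j$.\qed

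\section{Optimality of the geometric condition}\label{sec:conv}

In this section $a,c,k,r$ refer to $j=1$.

\begin{lemma}\label{lem:arrival}
Suppose that for each $\e\in(0,1)$ there are $\lambda\in(0,1)$ and $t_0>0$ such that
\[
\partial_tu>0\quad\text{and}\quad1-\e\le\frac{c|\nabla u|}{\partial_tu}\le1+\e\qquad\text{on }\{u=\lambda,\ t\ge t_0\}.
\]
Then $U$ is asymptotically convex.
\end{lemma}

\begin{proof}
Let $d:=\dist(\cdot,U)$, and take $D$ such that $u<\lambda$ when $d>D$ and $t\le t_0$. For $d(x)>D$ there is a unique time $\vartheta(x)$ with $u(\vartheta(x),x)=\lambda$. The function $\vartheta$ is $C^1$, it is bounded on $\{d=D+1\}$, and $1-\e\le c|\nabla\vartheta|\le1+\e$. Following a curve of steepest descent, and then a segment towards a nearest point of $\ol U$, we get
\[
(1-\e)d-C\le c\,\vartheta\le(1+\e)d+C\quad\text{in }\{d\ge D+1\}.
\]

Let $x$ be the midpoint of $y,z\in U$, with $|y-z|=2s$ and $d(x)$ large. For $M>0$, follow a curve of steepest ascent of length $Ms$, from $x$ to a point $x'$. Then
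\[
(1-\e)(d(x)+Ms)\le(1+\e)d(x')+2C.
\]
On the other hand,
\[
d(x')^2\le\tfrac12\big(|x'-y|^2+|x'-z|^2\big)=|x'-x|^2+s^2\le(M^2+1)s^2.
\]
Hence $\limsup_{s\to+\infty}d(x)/s\le\frac{1+\e}{1-\e}\sqrt{M^2+1}-M$, uniformly in $y,z$. Let $\e\to0$, and then $M\to+\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Assume $(ii)$ and fix $\lambda\in I_1$. Convergence to the profiles holds in $C^2_{loc}$. So, on $\{u=\lambda\}$, we have $|\nabla u|\to P(\lambda)$ and $\partial_tu=\Delta u+f(u)\to cP(\lambda)$ as $t\to+\infty$. Lemma~\ref{lem:arrival} gives $(i)$.

Next, consider the tails $z$ of sequences of limit solutions of $u$ itself. We claim that $\supp\mu_z\subset\partial B_k$ in the two cases of the theorem. If $c^2>4r$, this is Lemma~\ref{lem:fast}.

In the Fisher-KPP case, fix $\e\in(0,r)$. There are $\delta,\lambda_0>0$ such that the solution $u^V$ issued from any $V\in\mc U$ satisfies
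\[
\partial_tu^V\ge(2r-\e)u^V\quad\text{wherever }t\ge1/\delta,\ \ \diam V\le\delta t,\ \ e^{-\delta t}\le u^V\le\lambda_0.
\]
Indeed, take a sequence of counterexamples with $\delta,\lambda_0\to0$. Move a point of $V$ to the origin, and rotate the offending point onto $\R^+\eN$. Then \eqref{setting} holds, and the sequence is near the front by \eqref{macro} and \eqref{upper}. This contradicts Lemma~\ref{lem:edge}, since $ck=2r$.

Let $v=\lim u(t_n+\cdot,x_n+\cdot)\not\equiv0$. For $R$ large, depending only on $K$ and $N$, the part of $U$ outside $B_{Rt_n}(x_n)$ does not affect this limit. Cover the rest by $J$ truncations $U[A]$ of diameter at most $\delta t_n/2$, with $J$ independent of $n$ and $v$. Along a subsequence, the corresponding solutions have limits $v^1,\dots,v^J$. Since $f$, extended by $0$, is subadditive,
\[
\max_lv^l\le v\le\sum_lv^l.
\]
Moreover $\partial_tv^l\ge(2r-\e)v^l$ wherever $v^l<\lambda_0$. Therefore
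\[
v(t+s,x)\ge\min\big(\lambda_0,\ J^{-1}e^{(2r-\e)s}v(t,x)\big)\quad\text{for }s\ge0.
\]
Every tail thus satisfies $z(t+s,x)\ge J^{-1}e^{(2r-\e)s}z(t,x)$. By \eqref{pure}, $|\kappa|^2+r\ge2r-\e$ on $\supp\mu_z$. As $r=k^2$, the claim follows.

Now assume $(iii)$. For every tail, $z(0,\cdot)$ is one-dimensional in some direction $\nu$, and monotone. Its second derivatives orthogonal to $\nu$ vanish, so $\supp\mu_z\subset\{\pm k\nu\}$. Monotonicity leaves only one of these two points. Hence $\partial_tz=c|\nabla z|>0$. By compactness, the hypothesis of Lemma~\ref{lem:arrival} holds with $\lambda$ close to $a$, and $(i)$ follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:geom}]
Suppose that \eqref{opening} holds and \eqref{ac} fails. There are $y_n,z_n\in U$ whose midpoints $x_n$ satisfy $d_n:=\dist(x_n,U)\ge\e|y_n-z_n|\to+\infty$. Take $\xi_n\in\pi_{x_n}$ and $e_n:=(x_n-\xi_n)/d_n$. Both $|y_n-\xi_n|$ and $|z_n-\xi_n|$ are $O(d_n)$. So \eqref{opening} gives $e_n\cdot(y_n-\xi_n)\le o(d_n)$ and $e_n\cdot(z_n-\xi_n)\le o(d_n)$. Averaging yields $d_n\le o(d_n)$, a contradiction.

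The function $\gamma(s):=s\sin(\ln\ln(3+|s|))$ is Lipschitz, so its subgraph satisfies \eqref{thick}. On an interval of length $R$ with $(-\e R,\e R)$ removed, the oscillation of $\gamma'$ tends to $0$ as $R\to+\infty$, uniformly in the interval. Hence $\gamma$ is within $o(R)$ of an affine function on every interval of length $R$. This gives \eqref{ac}.

Finally, every unit vector of the $(x_1,x_2)$-plane with $\nu_2\le|\nu_1|$ is a limit of $y/|y|$, with $y\in U$ and $|y|\to+\infty$. So $\mc O(x)\ge\cos(\pi/4)$ for all $x\notin\ol U$, and \eqref{opening} fails.
\end{proof}

\section{Open questions}\label{sec:open}

The equivalence of $(i)$ and $(ii)$ holds for every $f$ with the invasion property. We have not proved that $(iii)$ implies $(i)$ in one case: when $m=1$, $c_1=2\sqrt{f'(0)}$, and $f$ is not of Fisher-KPP type. By Section~\ref{sec:conv}, it would suffice to extend Lemma~\ref{lem:fast} to that case.

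Monotonicity cannot be dropped from $(iii)$, as the unions of parallel slabs in \cite[Section 8]{HR} show. We do not know a description of the sets $U$ for which all profiles are one-dimensional but some are not monotone.

\end{document}
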